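\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\lk}{\mathrm{link}}
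\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\tn}{\tilde n}

\begin{document}
\title[Modular knots of a given length]{Modular knots with prescribed length and linking number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Closed geodesics on the modular surface are knots in the complement of a trefoil. We show that for almost every length, with a power saving bound on the exceptions, the closed geodesics of that single length realize every small linking number with the trefoil that congruences allow, and that those with a given linking number are equidistributed. We determine their number, the leading term of their deviation from the Liouville measure, and the exact range of linking numbers for which equidistribution holds. A reciprocity obstruction shows that exceptional lengths do occur. The proof uses the action of split primes on class groups and a uniform spectral gap for real powers of eta quotients.
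\end{abstract}

\maketitle

\section{Introduction}
Let $\calM=\PSL_2(\bbZ)\bs\bbH$ be the modular surface and let $\mu$ be the Liouville probability measure on $T^1\calM$. This space is homeomorphic to the complement of a trefoil in $S^3$. An oriented primitive closed geodesic $\gamma$ therefore has a linking number $\lk(\gamma)$ with the trefoil, which Ghys \cite{Ghys} identified with the Rademacher function. We study the closed geodesics for which the length $\ell(\gamma)$ and the linking number are both prescribed.

Earlier results average over the length. Let $\calC_n(T)$ be the set of primitive closed geodesics with $\lk(\gamma)=n$ and $\ell(\gamma)\le T$, and write $\tn=\pi n/3$. Sarnak and Mozzochi \cite{Sarnak10,Mozzochi} proved that, uniformly for $|n|\le e^{T/10}$,
\begin{equation}\label{e:SM}
|\calC_n(T)|\sim\frac{e^T}{3(T^2+\tn^2)}.
\end{equation}
Kelmer \cite{Kelmer} showed that for fixed $n$ the union $\calC_n(T)\cup\calC_{-n}(T)$ becomes equidistributed with respect to $\mu$. He left open the equidistribution of $\calC_n(T)$ itself and the rate of convergence. Without a condition on the linking number no averaging is needed, since by Duke's theorem \cite{Duke} the geodesics of one length already equidistribute. We prove a theorem of Duke's type for a prescribed linking number.

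The possible lengths are $T_t=2\,\mathrm{arccosh}(t/2)$, where $t\ge3$ is the trace of the corresponding conjugacy class in $\SL_2(\bbZ)$. Let $\calC(t,n)$ be the set of primitive closed geodesics with trace $t$ and linking number $n$. Call $(t,n)$ \emph{admissible} if the following conditions hold:
\begin{itemize}
\item if $3\nmid n$ then $3\nmid t$, and if $3\mid n$ then $3\mid t$ or $t\equiv\pm2\pmod 9$;
\item if $n$ is odd then $t$ is even;
\item if $n$ is even then $(-1)^{n/2}t$ is $3$ mod $4$, $6$ mod $8$, or $2$ mod $16$.
\end{itemize}
For all other pairs $\calC(t,n)$ is empty. Let $h_{12}(t,n)$ count the primitive closed geodesics of trace $t$ with $\lk(\gamma)\equiv n\pmod{12}$. For admissible pairs and for the traces considered below, this is an explicit sum of class numbers, of size $t^{1+o(1)}$ (Proposition \ref{p:local}).

\begin{thm}\label{t:count}
There are $\delta\in(0,\frac1{10}]$ and a set $\calE\subset\bbN$ with $|\calE\cap[1,X]|=O(X^{1-3\delta})$ such that for every trace $t\notin\calE$ and every $n\in\bbZ$,
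\[|\calC(t,n)|=\frac{4T_t}{T_t^2+\tn^2}\,h_{12}(t,n)+O(t^{1-3\delta}).\]
Moreover, if $t\notin\calE$ and $|n|\le t^\delta$, then $\calC(t,n)$ is nonempty if and only if $(t,n)$ is admissible.
\end{thm}

To describe the distribution of these geodesics put
\[\Xi(T,n)=\frac{T^2-\tn^2}{T^2+\tn^2}\cdot\frac{\log(T^2+\tn^2)}{T}.\]

\begin{thm}\label{t:main}
Let $t\notin\calE$, $T=T_t$ and $|n|\le t^\delta$, with $(t,n)$ admissible. For any $F\in C_c^\infty(T^1\calM)$,
\begin{equation}\label{e:main}
\frac1{|\calC(t,n)|}\sum_{\gamma\in\calC(t,n)}\frac1{\ell(\gamma)}\int_\gamma F=\big(1+\Xi(T,n)\big)\int F\,d\mu+O_F\Big(\frac1T\Big).
\end{equation}
An arbitrary sequence of nonempty sets $\calC(t,n)$, with $t\to\infty$ outside $\calE$, is equidistributed with respect to $\mu$ if and only if $\log(2+|n|)=o(T)$.
\end{thm}

For fixed $n$ we have $\Xi(T,n)\sim 2\log T/T$, so $\log T/T$ is the true rate of equidistribution. For $|n|=t^{a+o(1)}$ with $0<a<\delta$, exactly the proportion $a$ of the mass escapes to the cusp. Summing over the trace answers both of the questions in \cite{Kelmer} mentioned above, with no exceptional set.

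\begin{thm}\label{t:average}
For all large $T$ and all $|n|\le e^{\delta T/4}$, formula \eqref{e:main} holds with $\calC_n(T)$ in place of $\calC(t,n)$. An arbitrary sequence of nonempty sets $\calC_n(T)$ with $T\to\infty$ is equidistributed if and only if $\log(2+|n|)=o(T)$.
\end{thm}

\begin{rem}
By the entropy method of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}, any $t^{1-o(1)}$ of the geodesics of discriminant $t^2-4$ equidistribute (see \cite[\S1]{AE}). Qualitative equidistribution is thus essentially a counting problem. What is new here is the count for a single length, together with the rate and the term $\Xi$. The effective theorem of Aka and Einsiedler \cite{AE} needs a proportion of the geodesics much larger than $1/T$, so it does not apply to $\calC(t,n)$.
\end{rem}

\begin{rem}
Burrin and von Essen \cite{BvE} extended the count \eqref{e:SM} to other Fuchsian groups, and Ueki \cite{Ueki} treated residues of linking numbers by dynamical methods. These results also average over the length. For the related problem of Dedekind sums with a fixed denominator, El-Baz, Str\"ombergsson and Wu \cite{ESW} recently obtained a Cauchy limit law. Theorem \ref{t:count} is a local limit law, in that it detects each value of the linking number.
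\end{rem}

As in \cite{Kelmer}, there is a version for quadratic irrationals. Let $x=[\overline{n_1,\ldots,n_{2m}}]\in(0,1)$ be a purely periodic continued fraction, written with its minimal even period, and let $\Alt(x)=-n_1+n_2-\ldots+n_{2m}$. Let $Q(t,n)$ be the set of such $x$ with $\Alt(x)=n$ whose closed geodesic has trace $t$.

\begin{thm}\label{t:Q}
As $t\to\infty$ outside $\calE$, uniformly over admissible pairs with $|n|\le t^\delta$, we have for any $f\in C([0,1])$
\[\frac1{|Q(t,n)|}\sum_{x\in Q(t,n)}f(x)\longrightarrow\frac1{\log2}\int_0^1\frac{f(x)\,dx}{1+x}.\]
\end{thm}

One might hope that Theorem \ref{t:count} holds for all large traces. It does not.

\begin{thm}\label{t:obstruction}
If $t=m^2+2$ with $m$ odd, then every closed geodesic of trace $t$ has linking number divisible by $8$, although $(t,12)$ is admissible. Hence any set $\calE$ as in Theorem \ref{t:count} has $|\calE\cap[1,X]|\gg\sqrt X$ for large $X$.
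\end{thm}

\begin{rem}
Theorem \ref{t:obstruction} follows quickly from a classical congruence for Dedekind sums. It is a reciprocity obstruction, of the kind found for Apollonian packings in \cite{HKRS}. We do not know whether $\calE$ can be taken of size $O(\sqrt X)$. Our $\delta$ is small, and we obtain no asymptotic formula for $|\calC(t,n)|$ when $|n|$ is a large power of $t$.
\end{rem}

The proof starts, as in \cite{Sarnak10}, from the characters $e^{2\pi i\theta\,\lk(\gamma)}$. Following Linnik's ergodic method (see \cite{ELMV}), we let split primes permute the geodesics of trace $t$. A Cauchy--Schwarz argument in the style of Daboussi and K\'atai \cite{Katai,BSZ} then leads to sums over closed geodesics of \emph{all} traces on $\Gamma_0(N)\bs\bbH$, twisted by the multiplier of $(\eta(z)/\eta(Nz))^{24\theta}$. For a power saving $N$ must be a power of $t$, so we need a twisted spectral gap that is uniform in $N$. We show that if this gap failed there would be congruence subgroups with eigenvalues at most $3/16+o(1)$, which is excluded by \cite{KS}.

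\section{Background and notation}
We write $e(x)=e^{2\pi ix}$. Implied constants are absolute, except that they may depend on an arbitrarily small $\varepsilon>0$ and on any subscripts.

\subsection{The modular surface}
Let $G=\PSL_2(\bbR)$, $\Gamma=\PSL_2(\bbZ)$ and $Y_1=\Gamma\bs G=T^1\calM$. We regard
\[H=\tfrac12\mat100{-1},\quad U=\mat0100,\quad V=\mat0010,\quad P=\tfrac{U+V}2,\quad W=\tfrac{U-V}2\]
as left invariant vector fields, and put $K=\exp(\bbR W)$. The geodesic flow is right multiplication by $a_r=\exp(rH)$.

A \emph{congruence cover} is a space $Y=\Gamma'\bs G$ with $\Gamma'\subseteq\Gamma$ a congruence subgroup. We write $d_Y$ for its degree, $\mu$ for its invariant probability measure, and $\norm\cdot$ for the norm of $L^2(Y,\mu)$. We put $\norm F_{C^1}=\sup(|F|+|HF|+|PF|+|WF|)$. The height $\hgt(x)$ of $x\in Y$ is the imaginary part of the point below $x$ in the standard fundamental domain of $\Gamma$. It satisfies $\hgt(xa_r)\le e^{|r|}\hgt(x)$.

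\subsection{Periodic points}
Let $\calP_t(Y)=\{x\in Y:xa_{T_t}=x\}$ and $\calP_t=\calP_t(Y_1)$. These are finite unions of closed orbits, and $m_t$ denotes arc length on them. To $x=\Gamma g\in\calP_t$ we attach the conjugacy class of $A_x=ga_{T_t}g^{-1}=\mat abcd\in\SL_2(\bbZ)$, which has trace $t$, and its \emph{content} $\ff=\gcd(b,c,a-d)$.

A content $\ff$ occurs exactly when $D=(t^2-4)/\ff^2$ is an integer congruent to $0$ or $1$ modulo $4$. By the class number formula the points of content $\ff$ have measure $2\sqrt D\,L(1,\chi_D)$, which is $D^{1/2+o(1)}$ by Siegel's theorem (see \cite{Sarnak82,ELMV}). This and the prime geodesic theorem give
\begin{equation}\label{e:total}
m_t(\calP_t)\ll t^{1+\varepsilon},\qquad\sum_{t\le X}m_t(\calP_t)\ll X^2.
\end{equation}
For $B\ge1$ we also have
\begin{equation}\label{e:cusp}
\sum_{t\le X}m_t(\hgt>B)\ll B^{-1}X^2\log X.
\end{equation}
Indeed, the axis of $\mat abcd$ has radius $\sqrt{t^2-4}/(2|c|)$, so it rises above height $B$ only if $|c|\le X/B$. Conjugating by a translation, we may take $0\le d<|c|$. Then $c$ and $d$ determine $t$ modulo $c$. There are thus $O(X)$ matrices for each $c$, and each contributes $O(\log X)$.

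\subsection{Linking numbers}
Let $\Delta=\eta^{24}$, and put $\bD(g)=\Delta(gi)(ci+d)^{-12}$ for $g=\mat abcd\in G$. This is a nowhere vanishing function on $Y_1$. Since $\Delta$ is holomorphic of weight $12$, every local branch of its logarithm satisfies
\begin{equation}\label{e:holo}
(H-iP)\log\bD=0,\qquad W\log\bD=6i.
\end{equation}
By the product expansion, each derivative of $\log\bD$ along the above vector fields is $O(\hgt)$, and
\begin{equation}\label{e:size}
\log|\bD|=-2\pi\,\hgt+6\log\hgt+O(1).
\end{equation}

Let $\alpha=d\arg\bD$, a closed real $1$-form. Ghys \cite{Ghys} proved that $\lk(\gamma)=\frac1{2\pi}\int_\gamma\alpha=\Psi(A_\gamma)$, where $A_\gamma$ is the conjugacy class of $\gamma$ and $\Psi$ is the Rademacher function. For $x\in\calP_t$ we write $\lk(x)=\Psi(A_x)$. This is $\frac1{2\pi}\int\alpha$ along the orbit from $x$ to $xa_{T_t}$.

A matrix of trace $t\ge3$ is conjugate to a positive word in $R=\mat1101$ and $L=\mat1011$. The class function $\Psi$ is given by either of the formulas
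\begin{equation}\label{e:Psi}
\begin{aligned}
\Psi(R^{n_1}L^{n_2}\cdots L^{n_{2m}})&=n_1-n_2+\ldots-n_{2m},\\
\Psi\mat abcd&=t/c-12s(d,c)-3\qquad(c>0),
\end{aligned}
\end{equation}
where $s(d,c)$ is the Dedekind sum \cite{RG}. Our theorems are symmetric under $n\mapsto-n$, so the orientation of the trefoil does not matter.

\subsection{Spectral gap and Hecke correspondences}
Kim and Sarnak \cite{KS} proved that on any congruence surface the nonzero Laplace spectrum lies in $[\frac{25}{64}\cdot\frac{39}{64},\infty)$. Thus a $K$-invariant function $h\in L^2(Y)$ on a congruence cover satisfies, for $r\ge0$,
\begin{align}
\norm{h-\mu(h)}^2&\le5\big(\norm{Hh}^2+\norm{Ph}^2\big),\label{e:poincare}\\
\ip{h(\cdot\,a_r)}h&=|\mu(h)|^2+O\big(e^{-25r/64}\norm h^2\big).\label{e:mixing}
\end{align}

Identify $\Gamma g\in Y_1$ with the lattice $\bbZ^2g$, up to scaling. For squarefree $N$, a point $x$ of $Y_N=\Gamma_0(N)\bs G$ is then a pair of lattices $\Lambda\supset\Lambda'$ of index $N$. We write $x_0,x_1\in Y_1$ for the classes of $\Lambda,\Lambda'$, and $\alpha_0,\alpha_1$ for the two corresponding pullbacks of $\alpha$. The bounds of Deligne and of \cite{KS} for Hecke eigenvalues give (see \cite{COU}), for $u,u'\in L^2(Y_1)$,
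\begin{equation}\label{e:hecke}
\int_{Y_N}u(x_0)\overline{u'(x_1)}\,d\mu(x)=\mu(u)\overline{\mu(u')}+O\big(N^{-3/8}\norm u\norm{u'}\big).
\end{equation}

\section{Closed geodesics of a given trace}
In this section we collect the arithmetic facts about a single trace, prove Theorem \ref{t:obstruction}, and reduce Theorem \ref{t:Q} to Theorem \ref{t:main}.

\subsection{Linking numbers modulo 12}
The abelianization $\xi:\SL_2(\bbZ)\to\bbZ/12\bbZ$ is given by $\xi(R)=1$ and $\xi(L)=-1$, and it has $\xi(-I)=6$. For $q\mid12$ its reduction modulo $q$ factors through $\SL_2(\bbZ/q\bbZ)$. By \eqref{e:Psi} we have $\lk(x)\equiv\xi(A_x)\pmod{12}$.

\begin{lem}\label{l:table}
Let $A$ have trace $t\ge3$ and content $\ff$. Then $3\mid\xi(A)$ if and only if $3\mid t\ff$. If $t$ is odd then $\xi(A)\equiv t+1\pmod4$. If $t$ is even and $\ff$ is odd then $\xi(A)$ is odd. If $\ff$ is even then $\xi(A)\equiv\ff+\frac{t-2}2\pmod4$.
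\end{lem}
\begin{proof}
In $\SL_2(\bbZ/3\bbZ)$ the kernel of $\xi$ consists of $\pm I$ and the elements of trace $0$. In $\SL_2(\bbZ/2\bbZ)$ it consists of $I$ and the elements of trace $1$. This gives the first and third claims. For odd $t$ we have $A^3\equiv-tI\pmod4$, which gives the second.

If $\ff$ is even, write $A=I+2\mat{a'}{b'}{c'}{d'}$. Then $\xi(A)\equiv2(a'+b'+c')\pmod4$, because both sides are homomorphisms on $\Gamma(2)$ that agree on $R^2$, $L^2$ and $-I$. From $\det A=1$ we get $a'\equiv d'\pmod2$ and $\frac{t-2}2\equiv2(a'+b'c')\pmod4$. Finally $\ff\equiv2(b'+c'+b'c')\pmod4$, and the last claim follows.
\end{proof}

\subsection{The action of primes}
For a prime $p$ and a function $\Phi$ on $\calP_t$, let $D_p\Phi(\Lambda)$ be the sum of $\Phi(\Lambda')$ over the sublattices $\Lambda'\subset\Lambda$ of index $p$ that are invariant under $a_{T_t}$. For split $p$ this is the action of the two ideals above $p$. Let $\one_j$ be the indicator function of $\{x\in\calP_t:\lk(x)\equiv j\bmod12\}$.

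\begin{lem}\label{l:Dp}
The operator $D_p$ is symmetric with respect to $m_t$. If $p\ge5$ and $p^2\nmid t^2-4$, then
\begin{equation}\label{e:Dp}
D_p\one_j=\Big(1+\Big(\frac{t^2-4}p\Big)\Big)\one_{pj}.
\end{equation}
For all $t$ and all primes $p\ne q$,
\begin{equation}\label{e:DpDq}
\int_{\calP_t}D_p\Phi\,\overline{D_q\Phi}\,dm_t=\int_{\calP_t(Y_{pq})}\Phi(x_0)\overline{\Phi(x_1)}\,dm_t(x).
\end{equation}
\end{lem}
\begin{proof}
All the maps below commute with the flow, so they preserve arc length locally. The integral of $\Phi'\,D_p\Phi$ over $\calP_t$ equals that of $\Phi'(x_0)\Phi(x_1)$ over $\calP_t(Y_p)$. The involution $(\Lambda,\Lambda')\mapsto(\Lambda',p\Lambda)$ exchanges $x_0$ and $x_1$, which gives the symmetry. Similarly, triples $\Lambda\supset\Lambda',\Lambda''$ with indices $p,q$ correspond bijectively to pairs $\Lambda'\supset p\Lambda''$ of index $pq$. This gives \eqref{e:DpDq}.

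If $p^2\nmid t^2-4$, then $A=A_x$ is not scalar modulo $p$, so it has $1+(\frac{t^2-4}p)$ invariant lines. In suitable bases, passing to an invariant sublattice replaces $A$ by $\sigma A\sigma^{-1}$ with $\sigma=\mathrm{diag}(p,1)$. The character $A\mapsto\xi(\sigma A\sigma^{-1})$ of $\SL_2(\bbZ/12\bbZ)$ sends $R$ to $p$, so it equals $p\xi$. Since $p^2\equiv1\pmod{12}$, we get \eqref{e:Dp}.
\end{proof}

By Lemma \ref{l:table}, the trace and the content determine $\gcd(\lk(x),12)$. We denote this number by $g(t,\ff)$.

\begin{prop}\label{p:local}
If $(t,n)$ is not admissible then $m_t(\one_n)=0$. If it is admissible and $t^2-4$ is not three times a square, then, with $g=\gcd(n,12)$ and $D=(t^2-4)/\ff^2$,
\[m_t(\one_n)=\frac2{\varphi(12/g)}\sum_{\ff:\,g(t,\ff)=g}\sqrt D\,L(1,\chi_D)\gg t^{1-\varepsilon}.\]
\end{prop}
\begin{proof}
If the content $\ff$ occurs then so does $\gcd(\ff,12)$, with the same value of $g(t,\ff)$. The contents $2$, $4$ and $3$ occur exactly when $t\equiv2\pmod4$, $t\equiv\pm2\pmod{16}$ and $t\equiv\pm2\pmod9$ respectively, and the conditions at $2$ and $3$ are independent. Comparing with Lemma \ref{l:table}, we see that $(t,n)$ is admissible exactly when $g(t,\ff)=g$ for some content $\ff\mid12$ that occurs. This gives the first claim and the lower bound for the sum.

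If $t^2-4$ is not three times a square, then $\sqrt{t^2-4}\notin\mathbb Q(e(1/12))$, so every reduced class modulo $12$ contains primes with $(\frac{t^2-4}p)=1$. For such $p$, integrating \eqref{e:Dp} and using symmetry gives $m_t(\one_j)=m_t(\one_{pj})$. So the $\varphi(12/g)$ classes $j$ with $\gcd(j,12)=g$ have equal measure.
\end{proof}

For $12\mid n$ the local conditions are those for traces in the commutator subgroup, which appear in the work of Ghosh, Meiri and Sarnak \cite{GMS}.

\subsection{The reciprocity obstruction}
\begin{proof}[Proof of Theorem \ref{t:obstruction}]
Take a representative $\mat abcd$ with $c>0$. Since $t$ is odd, so is $c$. From $d^2-td+1\equiv0\pmod c$ we get $(d-1)^2\equiv m^2d\pmod c$. Hence $d$ is a square modulo every prime $p\mid c$. (If $p\mid m$ then $d\equiv1\pmod p$.) So $(\frac dc)=1$.

For odd $c$ we have $12c\,s(d,c)\equiv c+1-2(\frac dc)\pmod8$, see \cite[Chapter 3]{RG}. As $t\equiv3\pmod8$, formula \eqref{e:Psi} gives
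\[c\Psi\equiv3-(c-1)-3c=4(1-c)\equiv0\pmod8.\]
Finally $t\equiv3\pmod4$, and either $3\mid t$ or $t\equiv2\pmod9$. So $(t,12)$ is admissible.
\end{proof}

\subsection{Equidistribution}
The next lemma gives the ``only if'' statements in Theorems \ref{t:main} and \ref{t:average}, on taking $F$ with $\mu(F)>1-c$.

\begin{lem}\label{l:escape}
Let $0<c<1$ and let $F\in C_c(Y_1)$ with $0\le F\le1$. For large $T$, every closed geodesic with $\ell(\gamma)\le T$ and $|\lk(\gamma)|\ge e^{cT}$ satisfies $\int_\gamma F\le(1-c)\ell(\gamma)$.
\end{lem}
\begin{proof}
Since $\alpha(H)\ll\hgt$, the geodesic reaches a height $\gg e^{cT}/T$. Around that point $F$ vanishes for a time $2cT-O_F(\log T)\ge c\,\ell(\gamma)$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{t:main} implies Theorem \ref{t:Q}]
One of the two sheets of the cross section of Series \cite{Series} is parametrized by $(x,y)\in(0,1)^2$. The point $(x,y)$ is where the geodesic from $-y$ to $1/x$ meets the imaginary axis, and in flow box coordinates $d\mu=\frac3{\pi^2}(1+xy)^{-2}dx\,dy\,dr$. By \eqref{e:Psi}, the geodesics of $\calC(t,-n)$ cross this sheet exactly at the points $(x,x^*)$ with $x=[\overline{n_1,\ldots,n_{2m}}]\in Q(t,n)$ and $x^*=[\overline{n_{2m},\ldots,n_1}]$.

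For $f\in C_c^\infty((0,1)^2)$, apply \eqref{e:main} to the product of $f$ with a bump function in $r$. This gives
\[\frac1{T|\calC(t,-n)|}\sum_{x\in Q(t,n)}f(x,x^*)=\big(1+\Xi(T,n)\big)\frac3{\pi^2}\iint\frac{f\,dx\,dy}{(1+xy)^2}+o(1).\]
If $(x,x^*)$ is within $\epsilon$ of the boundary, then one of $n_1,n_2,n_{2m-1},n_{2m}$ is $\gg1/\epsilon$. The product of all the $n_i$ is at most $t$, so each geodesic has $O(T/\log(1/\epsilon))$ such crossings. The formula therefore extends to $f\in C([0,1]^2)$. Now divide by the case $f=1$, noting that $|\Xi(T,n)|\le\delta+o(1)$.
\end{proof}

\section{Proof of the main theorems}
We first state two propositions and deduce Theorems \ref{t:count}--\ref{t:average} from them. The propositions are proved in the remaining subsections.

\subsection{The twisted sums}
Let $Y$ be a congruence cover, and let $\beta$ be a smooth closed real $1$-form on $Y$ such that $\beta(W)=k/2$ is constant, with $|k|\le\frac12$. An element $g$ of the universal cover $\tilde G$ determines a homotopy class of paths from $x$ to $xg$. The formula
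\[\pi_\beta(g)f(x)=\exp\Big(i\int_x^{xg}\beta\Big)f(xg)\]
defines a unitary representation of $\tilde G$ on $L^2(Y)$. A vector has \emph{weight} $m$ if $W$ acts on it by $im/2$. All weights lie in $k+2\bbZ$, and the vectors of weight $k$ are the $K$-invariant functions. For a smooth vector put
\[\calD(f)=\norm{\pi_\beta(H)f}^2+\norm{\pi_\beta(P)f}^2,\qquad S(f)^2=\norm f^2+\calD(f)+\norm{\pi_\beta(W)f}^2.\]

On $Y_1$, for $|\theta|\le\frac1{24}$, we write $\pi_\theta=\pi_{\theta\alpha}$ and
\[I(\theta)=\int_{Y_1}|\bD|^{2|\theta|}d\mu,\qquad\phi_\theta=I(\theta)^{-1/2}|\bD|^{|\theta|}.\]
The unit vector $\phi_\theta$ corresponds to the power of $\eta$ used in \cite{Sarnak10}. By \eqref{e:size} and the bound preceding it, $\phi_\theta$ and each of its derivatives in $\pi_\theta$ are bounded functions, uniformly in $\theta$. For bounded $F$ define
\[M_\theta(T,F)=\frac{\ip{F\,\pi_\theta(a_T)\phi_\theta}{\pi_\theta(a_{-T})\phi_\theta}}{\ip{\pi_\theta(a_T)\phi_\theta}{\phi_\theta}}.\]
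The denominator is positive, by \eqref{e:cosh} below.

\begin{prop}\label{p:variance}
There are $\theta_0\in(0,\frac1{48})$ and $\delta_1>0$ with the following property. Put $M^*_\theta=M_\theta$ for $|\theta|\le\theta_0$ and $M^*_\theta=0$ otherwise. Then for all $|\theta|\le\frac1{24}$, all $j$, and all $F\in C^1(Y_1)$,
\[\sum_{X\le t<2X}\Big|\int_{\calP_t}\one_j\cdot\big(e(\theta\,\lk)F-M^*_\theta(T_t,F)\big)dm_t\Big|\ll\norm F_{C^1}X^{2-\delta_1}.\]
\end{prop}

\begin{prop}\label{p:model}
For $T\ge1$, $n\in\bbZ$ and $F\in C_c^\infty(Y_1)$, the integral $\int_{-\theta_0}^{\theta_0}e(-n\theta)M_\theta(T,F)\,d\theta$ equals
\[\frac T{3(T^2+\tn^2)}\Big[\big(1+\Xi(T,n)\big)\mu(F)+O_F(1/T)\Big]+O_F(e^{-6\theta_0T}).\]
For $F=1$ the same holds with the square bracket replaced by $1$.
\end{prop}

\subsection{Fourier inversion}
\begin{proof}[Proof of Theorems \ref{t:count} and \ref{t:main}]
Let $E_t(F)$ be the absolute value in Proposition \ref{p:variance}, summed over $j$ modulo $12$ and integrated over $|\theta|\le\frac1{24}$. It is a seminorm in $F$, continuous for the supremum norm. The indicator function of $\{\lk=n\}$ is $12\cdot\one_n\int_{-1/24}^{1/24}e(\theta(\lk-n))\,d\theta$. Hence for every $n$,
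\begin{equation}\label{e:inversion}
\int_{\lk=n}F\,dm_t=12\,m_t(\one_n)\int_{-\theta_0}^{\theta_0}e(-n\theta)M_\theta(T_t,F)\,d\theta+O(E_t(F)).
\end{equation}

We want an exceptional set that does not depend on $F$. Take a locally finite smooth partition of unity $\sum_l\chi_l^2=1$ subordinate to coordinate cubes. Let $F_1,F_2,\ldots$ list the constant $1$ and the functions $c_l(1+|\mathbf k|)^{-5}\chi_l(x)e(\mathbf k\cdot x)$ with $\mathbf k\in\bbZ^3$, where the $c_l>0$ are so small that $\sum_i\norm{F_i}_{C^1}<\infty$. Expanding each $\chi_lF$ in a Fourier series, we write any $F\in C_c^\infty(Y_1)$ as $\sum b_iF_i$ with $b_i=O_F(1)$. So $E_t(F)\ll_FE_t^*:=\sum_iE_t(F_i)$, and $\sum_{X\le t<2X}E_t^*\ll X^{2-\delta_1}$.

Let $\delta=\min(\delta_1/6,\theta_0)$. Let $\calE$ consist of the $t$ with $E_t^*>t^{1-3\delta}$, the traces of proper powers, and the $t$ for which $t^2-4$ is three times a square. The last two kinds number $O(\sqrt X)$ up to $X$, so $|\calE\cap[1,X]|\ll X^{1-3\delta}$.

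For $t\notin\calE$ all orbits in $\calP_t$ have primitive length $T=T_t$. The left side of \eqref{e:inversion} is then $\sum_{\gamma\in\calC(t,n)}\int_\gamma F$, and $m_t(\one_n)=T\,h_{12}(t,n)$. Now insert Proposition \ref{p:model}. By \eqref{e:total}, the errors outside the square bracket total $O_F(t^{1-3\delta})$. The case $F=1$ is the formula of Theorem \ref{t:count}.

For admissible pairs with $|n|\le t^\delta$ the main term is $\gg t^{1-2\delta-\varepsilon}$, by Proposition \ref{p:local}. After adding finitely many $t$ to $\calE$, it is more than twice the error. This completes Theorem \ref{t:count}, and dividing by the case $F=1$ gives \eqref{e:main}. If $\log(2+|n|)=o(T)$ then $\Xi(T,n)\to0$, which gives equidistribution. The converse is Lemma \ref{l:escape}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:average}]
The set $\calC_n(T)$ is the union of the $\calC(t,n)$ with $t\le X=2\cosh(T/2)$. By \eqref{e:total}, the traces with $t\le\sqrt X$ or $t\in\calE$ account for $O(X^{2-2\delta})$ geodesics. By \eqref{e:SM} this is a proportion $O(X^{-\delta})$ of $\calC_n(T)$.

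For the other traces $|n|\le t^\delta$, so Theorem \ref{t:main} applies. Moreover $\Xi(T_t,n)=\Xi(T,n)+O((T-T_t)/T)$. By the preceding proof, $|\calC(t,n)|\ll m_t(\calP_t)/(T^2+\tn^2)$ for these $t$, and \eqref{e:total} gives $\sum_{t\le X}(T-T_t)m_t(\calP_t)\ll e^T$. By \eqref{e:SM}, the mean of $T-T_t$ over the remaining geodesics is therefore $O(1)$. This proves the formula, and the last claim follows as before.
\end{proof}

\subsection{Proof of Proposition \ref{p:model}}
We may assume that $F$ is real. Then $M_{-\theta}=\overline{M_\theta}$, so we take $0\le\theta\le\frac1{24}$. Define a function on $Y_1$ by
\[\Theta_r(x)=\log\bD(xa_r)+\overline{\log\bD(xa_{-r})}+12\log\cosh r,\]
using one continuous branch along the orbit. Then
\[\pi_\theta(a_r)\phi_\theta\cdot\overline{\pi_\theta(a_{-r})\phi_\theta}=(\cosh r)^{-12\theta}I(\theta)^{-1}e^{\theta\Theta_r}.\]
Since $\mathrm{Ad}(a_{-r})P=(\cosh r)P-(\sinh r)W$, equations \eqref{e:holo} show that $\log\bD(xa_r)+6\log\cosh r$ is annihilated by $\partial_r-\frac i{\cosh r}P$. This operator changes sign when we replace $r$ by $-r$ and conjugate. Hence
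\begin{equation}\label{e:transport}
\partial_r\Theta_r=\frac i{\cosh r}P\Theta_r.
\end{equation}

For $\theta>0$ the function $e^{\theta\Theta_r}$ decays rapidly in the cusp. By \eqref{e:transport} its integral does not depend on $r$, so it equals $I(\theta)$. It follows, for either sign of $\theta$, that
\begin{equation}\label{e:cosh}
\ip{\pi_\theta(a_r)\phi_\theta}{\phi_\theta}=\cosh(r/2)^{-12|\theta|}.
\end{equation}
For $\theta\ge0$ we get
\[M_\theta(T,F)=e^{-6\theta T}\big(1+O(e^{-T})\big)\frac{J(\theta)}{I(\theta)},\qquad J(\theta)=\int Fe^{\theta\Theta_T}d\mu.\]
Put $z=6(T+i\tn)$, so that $e(-n\theta)e^{-6\theta T}=e^{-z\theta}$. For $F=1$ we have $J=I$, and the claim follows from $2\,\mathrm{Re}(1/z)=T/(3(T^2+\tn^2))$.

Now let $F\in C_c^\infty(Y_1)$. We claim that $J,J',J''\ll_F1$, uniformly in $T$. Fix $l\le2$ and put $j_m(r)=\int(P^mF)\,\Theta_r^l\,e^{\theta\Theta_r}d\mu$. By \eqref{e:transport} and integration by parts, $j_m'=-ij_{m+1}/\cosh r$. On the support of $F$ we have $\Theta_r\ll_Fe^r$ and $e^{\theta\Theta_r}\ll e^{r/2}$ for $r\ge0$. So $j_3\ll_Fe^{5r/2}$. Integrating three times gives $j_2\ll_Fe^{3r/2}$, then $j_1\ll_Fe^{r/2}$, and finally $j_0\ll_F1$. This proves the claim.

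For $y>1$ the height has distribution $\frac3\pi y^{-2}dy$. Hence by \eqref{e:size},
\begin{align*}
I''(\theta)&=\frac3\pi\int_1^\infty\Big(16\pi^2+O\Big(\theta+\frac{\log2y}y\Big)\Big)y^{12\theta}e^{-4\pi\theta y}dy+O(1)\\
&=\frac{12}\theta+O(\log^2\theta).
\end{align*}
It follows that $I'\ll|\log\theta|$ and $I=1+O(\theta|\log\theta|)$. Since $J(0)=\mu(F)$, we obtain $(J/I)''=-12\mu(F)/\theta+O_F(\log^2\theta)$. That is,
\[J/I=\mu(F)(1-12\,\theta\log\theta)+u(\theta),\]
where $u(0)=0$ and $\sup|u'|+\int|u''|\ll_F1$. Integrate the term $u$ by parts twice, and use $\int_0^\infty e^{-z\theta}\theta\log\theta\,d\theta=-z^{-2}(\log|z|+O(1))$. This gives
\[\int_0^{\theta_0}e^{-z\theta}\frac JI\,d\theta=\mu(F)\Big(\frac1z+\frac{12\log|z|}{z^2}\Big)+O_F\big(|z|^{-2}+e^{-6\theta_0T}\big).\]
Taking twice the real part proves the proposition, because $|z|^{-2}=\mathrm{Re}(1/z)/(6T)$ and $\mathrm{Re}(z^{-2})=|z|^{-2}(T^2-\tn^2)/(T^2+\tn^2)$.\qed

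\subsection{Matrix coefficients}
Let $Y,\beta,k$ be as in \S4.1 and write $\pi=\pi_\beta$. We show that $\pi(a_r)$ has rank at most one, up to an exponentially small error that is uniform in $Y$ and $\beta$.

\begin{lem}\label{l:modulus}
Every $K$-invariant smooth vector $f$ satisfies
\begin{equation}\label{e:modulus}
\big\Vert\,|f|^2-\norm f^2\big\Vert_{L^1}\ll\norm f\,\calD(f)^{1/2}.
\end{equation}
There is an absolute $\lambda_0\in(0,\frac3{16}]$ such that the inequality $\calD(f)\le2\lambda_0\norm f^2$ cannot hold on a two dimensional space of such vectors.
\end{lem}
\begin{proof}
The derivatives of $|f|$ along $H$ and $P$ are bounded pointwise by $|\pi(H)f|$ and $|\pi(P)f|$. By \eqref{e:poincare}, $|f|$ is within $O(\calD(f)^{1/2})$ of a constant in $L^2$. This gives \eqref{e:modulus}.

Let $f_1,f_2$ be an orthonormal basis of a space as in the statement. Since $4f_1\bar f_2=\sum_{l=0}^3i^l(|f_1+i^lf_2|^2-2)$, the bound \eqref{e:modulus} gives $\norm{f_1f_2}_{L^1}\ll\lambda_0^{1/2}$. It also gives $\norm{\,|f_l|-1}\ll\lambda_0^{1/4}$, so that $\norm{f_1f_2}_{L^1}=1+O(\lambda_0^{1/4})$. For small $\lambda_0$ this is a contradiction.
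\end{proof}

\begin{lem}\label{l:rank}
Write $[v,v']=\ip{\pi(a_r)v}{v'}$ for smooth vectors and $r\ge0$.
\begin{enumerate}
\item With $\kappa=\lambda_0/2$,
\[[v_1,v_2][v_3,v_4]-[v_1,v_4][v_3,v_2]\ll e^{-\kappa r}\prod_{l=1}^4S(v_l).\]
\item Suppose that $k=0$, that $0<c\le\frac14$, and that $\calD(f)\ge c\norm f^2$ for all $K$-invariant smooth vectors. Then $[v,v']\ll_ce^{-cr/2}S(v)S(v')$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the differential equation given by the Casimir operator, as in Ratner \cite{Ratner}. This operator is
\[\Omega=-H^2-P^2+W^2=-H^2-H-VU.\]
On vectors of weight $k$ we have $\calD(f)=\ip{\Omega f}f+\frac{k^2}4\norm f^2$. Expanding $\norm{\pi(H\pm iP)f}^2\ge0$ gives $\calD(f)\ge\frac{|k|}2\norm f^2$. Hence $0\le\calD(f)\le2\ip{\Omega f}f$.

The vectors of weight $k$ in the spectral subspace $\Omega<\lambda_0$ are smooth, so by Lemma \ref{l:modulus} they span at most a line. If there is such a vector $v_0\neq0$, it generates an irreducible subrepresentation, which we call exceptional. The orthogonal complement is a direct integral of irreducible representations, each of which has $\Omega\ge\lambda_0$ or has no vector of weight $k$.

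Consider an irreducible component $\rho$ on which $\Omega=\lambda$. Let $u(r)=\ip{\rho(a_r)v}{v'}$ with $S(v)=S(v')=1$. Then $|u|,|u'|\le1$. Since $\mathrm{Ad}(a_r)V=e^{-r}V$,
\begin{equation}\label{e:ode}
u''+u'+\lambda u=e^{-r}\ip{\rho(a_r)Uv}{Vv'}=O(e^{-r}).
\end{equation}

Suppose first that $\lambda\ge c$, where $0<c\le\frac14$. Solutions of the homogeneous equation with bounded initial data are $O((1+r)e^{-cr})$, uniformly in $\lambda$. Variation of constants gives $u\ll_ce^{-cr/2}$.

Suppose next that $\rho$ has no vector of weight $k$. Then it belongs to the discrete series of $\tilde G$, with extreme weight $\pm m$ for some $m\ge\frac32$ (see \cite{Puk}). Here $\lambda=\frac m2(1-\frac m2)$. By density we may take $v,v'$ to be finite sums of weight vectors, and then $u,u'=O_{v,v'}(e^{-mr/2})$. Put $u_1=u'+\frac m2u$. The function $e^{(1-m/2)r}u_1$ tends to $0$, and by \eqref{e:ode} its derivative is $O(e^{-mr/2})$. So $u_1\ll e^{-r}$, and then $u\ll e^{-r/2}$, with absolute constants.

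Integrating these two bounds over the components proves (2). It also shows that the nonexceptional part of any $[v,v']$ is $O(e^{-\kappa r}S(v)S(v'))$.

Finally let $\rho$ be exceptional, so that $\lambda=\sigma(1-\sigma)$ with $0\le\sigma\le\frac14$. Solving \eqref{e:ode} gives
\[u=\calB(v,v')e^{-\sigma r}+O(e^{-r/2}),\qquad u'=-\sigma\calB(v,v')e^{-\sigma r}+O(e^{-r/2}),\]
where $\calB$ is a sesquilinear form with $\calB(v,v')\ll S(v)S(v')$. Thus $\calB(Hv,v')=-\sigma\calB(v,v')$. Also $\calB(Vv,v')=0$, because $\ip{\rho(a_r)Vv}{v'}=O(e^{-r})$. By the Poincar\'e--Birkhoff--Witt theorem the vectors $V^lH^mv_0$ span all finite sums of weight vectors, and these are dense for the norm $S$. So the functional $\calB(\cdot,v')$ is determined by its value at $v_0$. Hence $\calB$ has rank at most one, and (1) follows.
\end{proof}

\subsection{A uniform spectral gap}
On $Y_N$ consider $\beta=\theta'\alpha_0-\theta''\alpha_1$ and $v(x)=\phi_{\theta'}(x_0)\phi_{\theta''}(x_1)$. Then $\sup|v|+S(v)\ll1$, and $\pi_\beta(g)v(x)$ is the product of $\pi_{\theta'}(g)\phi_{\theta'}(x_0)$ and the conjugate of $\pi_{\theta''}(g)\phi_{\theta''}(x_1)$. Let $|F'|,|F''|\le1$ and $\tilde F(x)=F'(x_0)\overline{F''(x_1)}$. By \eqref{e:hecke}, uniformly in $r$ and $s$,
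\begin{multline}\label{e:product}
\ip{\tilde F\pi_\beta(a_r)v}{\pi_\beta(a_s)v}=\ip{F'\pi_{\theta'}(a_r)\phi_{\theta'}}{\pi_{\theta'}(a_s)\phi_{\theta'}}\\
\times\overline{\ip{F''\pi_{\theta''}(a_r)\phi_{\theta''}}{\pi_{\theta''}(a_s)\phi_{\theta''}}}+O(N^{-3/8}).
\end{multline}

\begin{prop}\label{p:gap}
For every $\theta_0>0$ there are $c>0$ and $N_0$ with the following property. Let $N\ge N_0$ be squarefree with $N\equiv1\pmod{24}$, let $\theta_0\le|\theta|\le\frac1{24}$, and let $\beta=\theta(\alpha_0-\alpha_1)$. Then $\calD(f)\ge c\norm f^2$ for all $K$-invariant smooth vectors $f$ on $Y_N$.
\end{prop}
\begin{proof}
We may assume that $\norm f=1$ and, by conjugation, that $\theta>0$. Since $N\equiv1\pmod{24}$, the quotient $\eta(z)/\eta(Nz)$ transforms under $\Gamma_0(N)$ by the nontrivial character $(\frac dN)$, see \cite[Theorem 1.64]{Ono}. Let $Y\to Y_N$ be the congruence double cover defined by this character. Let $\omega$ be the eta quotient divided by its absolute value. This is a $K$-invariant function on $Y$, odd under the deck transformation, with $d\omega=\frac i{24}(\alpha_0-\alpha_1)\omega$.

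Lift $f$ to $Y$. If $\theta\le\frac1{48}$, put $\vartheta=\theta$. Otherwise put $\vartheta=\theta-\frac1{24}$ and replace $f$ by the odd function $\omega f$. In both cases $|\vartheta|\le\frac1{48}$, and $\calD(f)$ is unchanged when computed in $\pi=\pi_{\vartheta(\alpha_0-\alpha_1)}$.

Let $v=\phi_\vartheta(x_0)\phi_\vartheta(x_1)$ and $h=v\bar f$. Then $h$ is $K$-invariant and $\norm h\ll1$. The twists cancel in this product, so
\[\ip{h(\cdot\,a_r)}h=\int_Y\big(\pi(a_r)v\cdot\bar v\big)\,\overline{\big(\pi(a_r)f\cdot\bar f\big)}\,d\mu.\]
By \eqref{e:modulus} and the bound $\norm{\pi(a_r)f-f}\le r\calD(f)^{1/2}$, the second factor is within $O((1+r)\calD(f)^{1/2})$ of $1$ in $L^1$. The first factor is bounded, and its integral is given by \eqref{e:product} and \eqref{e:cosh}. Comparing with \eqref{e:mixing}, we find an absolute $C$ such that for all $r\ge0$
\[\Big|\cosh(r/2)^{-24|\vartheta|}-|\mu(h)|^2\Big|\le Ce^{-25r/64}+C\big(N^{-3/8}+(1+r)\calD(f)^{1/2}\big).\]

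Now $\cosh(r/2)^{-24|\vartheta|}\ge e^{-r/4}$, and $\frac{25}{64}>\frac14$. Fix $r_1$ such that $Ce^{-25r_1/64}\le\tau$, where $\tau=\frac18e^{-r_1/4}$. Then fix $r_2\ge r_1$ with $\cosh(r_2/2)^{-24\theta_0}\le\tau$. Suppose that $N$ is so large and $\calD(f)$ so small that the last term above is at most $\tau$ for $r\le r_2$. Taking $r=r_1$ gives $|\mu(h)|^2\ge6\tau$. If $\theta>\frac1{48}$ this is impossible, since $h$ is odd. If $\theta\le\frac1{48}$ then $\vartheta\ge\theta_0$, and taking $r=r_2$ gives $|\mu(h)|^2\le3\tau$. This is again a contradiction.
\end{proof}

\subsection{Sums over closed orbits}
We pass from matrix coefficients to closed orbits by a smoothed form of the argument of Margulis \cite{Margulis}. Let $X$ be large and let $w$ be a $C^1$ function supported in $|T-2\log X|\le3$. For $F\in C^1(Y)$ put $\calN=d_Y\norm F_{C^1}\norm w_{C^1}$ and
\[\calT_\beta(F,w)=\sum_{t\ge3}\frac{w(T_t)}{t^2-4}\int_{\calP_t(Y)}\exp\Big(i\int_x^{xa_{T_t}}\beta\Big)F(x)\,dm_t(x).\]

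\begin{lem}\label{l:closed}
\begin{enumerate}
\item Let $v$ be a smooth vector with $\sup|v|+S(v)\ll1$, and suppose that $|\ip{\pi(a_T)v}v|\ge\varrho>0$ on the support of $w$. Then
\[\calT_\beta(F,w)=\int w(T)\frac{\ip{F\pi(a_T)v}{\pi(a_{-T})v}}{\ip{\pi(a_T)v}v}\,dT+O(\varrho^{-1}\calN X^{-\kappa/4}).\]
\item Under the hypothesis of Lemma \ref{l:rank}(2), $\calT_\beta(F,w)\ll_c\calN X^{-c/8}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\epsilon=X^{-\kappa/3}$ in case (1) and $\epsilon=X^{-c/6}$ in case (2). Cut $F$ off smoothly at a height that is a small constant multiple of $1/\epsilon$. By \eqref{e:cusp} this changes $\calT_\beta$ by $O(\calN\epsilon\log X)$. It changes the main term in (1) by $O(\varrho^{-1}\calN\epsilon)$. So we may assume that $g\mapsto xg$ is injective on the $\epsilon$-ball about the identity for all $x$ in the support of $F$.

Let $b\ge0$ be a smooth bump function on this ball in $\tilde G$, of integral $1$, with $b(g^{-1})=b(g)$ and first derivatives $O(\epsilon^{-4})$. Define smooth vectors $b_x$ by $\ip f{b_x}=(\pi(b)f)(x)$. Explicitly, $b_x(xg)=\mathrm{vol}(Y)\,b(g)\exp(-i\int_x^{xg}\beta)$, so $S(b_x)^2\ll d_Y\epsilon^{-5}$. We claim that
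\begin{equation}\label{e:closing}
\calT_\beta(F,w)=\int w(T)\int_YF(x)\ip{\pi(a_T)b_x}{b_x}\,d\mu(x)\,dT+O(\calN\epsilon).
\end{equation}

Let $\psi(g)\,dg$ be the image of the measure $b(g_1)w(T)b(g_2)\,dg_1\,dT\,dg_2$ under $(g_1,T,g_2)\mapsto g_1a_Tg_2$. The double integral in \eqref{e:closing} is the integral of $F$ against the diagonal of the kernel of $\pi(\psi)$. This diagonal is
\[\mathrm{vol}(Y)\sum_{g\in\tilde G:\,xg=x}\psi(g)\exp\Big(i\int_x^{xg}\beta\Big).\]
Computing eigenvectors and the trace, we see that $g_1a_Tg_2=s^{-1}a_\ell s$, where $s$ is within $O(\epsilon)$ of the identity, $\ell=T+O(\epsilon)$, and $\partial\ell/\partial T=1+O(\epsilon)$. By continuity in $g_1,g_2$ this identity holds in $\tilde G$. Such an element fixes $x$ exactly when $\ell=T_t$ and $xs^{-1}\in\calP_t(Y)$ for some $t$, and then the two loops are freely homotopic. With $\mathsf A=\{a_r\}$, the double integral therefore unfolds to
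\[\sum_t\int_{\mathsf A\bs G}\psi(s^{-1}a_{T_t}s)\int_{\calP_t(Y)}\exp\Big(i\int_x^{xa_{T_t}}\beta\Big)F(xs)\,dm_t(x)\,ds.\]
Here $F(xs)=F(x)+O(\epsilon\norm F_{C^1})$. By Weyl's integration formula, the quantity $4\sinh^2(\ell/2)\int_{\mathsf A\bs G}\psi(s^{-1}a_\ell s)\,ds$ is the density of $\ell$ under $\psi\,dg$. It thus equals $w(\ell)+O(\epsilon\norm w_{C^1})$, and for $|\psi|$ it is $O(\sup|w|)$. Since $4\sinh^2(T_t/2)=t^2-4$, the claim \eqref{e:closing} follows from \eqref{e:total}.

Part (2) follows from \eqref{e:closing} and Lemma \ref{l:rank}(2), since $\epsilon^{-5}X^{-c}=\epsilon$. For (1), Lemma \ref{l:rank}(1) gives
\[\ip{\pi(a_T)b_x}{b_x}\ip{\pi(a_T)v}v=\pi(b)\pi(a_T)v(x)\cdot\overline{\pi(b)\pi(a_{-T})v(x)}+O(d_Y\epsilon).\]
It remains to show that for $g_1,g_2$ in the support of $b$,
\[\ip{F\pi(g_1a_T)v}{\pi(g_2a_{-T})v}=\ip{F\pi(a_T)v}{\pi(a_{-T})v}+O(\epsilon\norm F_{C^1}).\]
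Write $g_2^{-1}g_1=\exp(s_1V)\,a_{s_2}\exp(s_3U)$ with $s_l=O(\epsilon)$, and put $g=g_2\exp(s_1V)$. Then
\[g_1a_T=ga_T\cdot a_{s_2}\exp(e^{-T}s_3U),\qquad g_2a_{-T}=ga_{-T}\cdot\exp(-e^{-T}s_1V).\]
The right hand factors move $v$ by $O(\epsilon)$ in norm, so we may replace both $g_1$ and $g_2$ by $g$. By unitarity, removing $g$ replaces $F$ by $F(\cdot\,g^{-1})=F+O(\epsilon\norm F_{C^1})$.
\end{proof}

\subsection{Proof of Proposition \ref{p:variance}}
Put $\theta_0=\kappa/2880$, and let $c\le\frac14$ be given by Proposition \ref{p:gap}. Assume that $\norm F_{C^1}\le1$ and that $X$ is large. Let
\[Z=X^{\kappa/12}\quad\text{if }|\theta|\le\theta_0,\qquad Z=X^{c/24}\quad\text{otherwise}.\]
Let $\calR$ be the set of primes $p\equiv1\pmod{24}$ in $[Z,2Z]$, so that $|\calR|\asymp Z/\log Z$.

Write $M(T)=M_\theta^*(T,F)$, and on $\calP_t$ put $\Phi=e(\theta\,\lk)F-M(T_t)$. If $|\theta|\le\theta_0$ and $|T-2\log X|\le3$, then \eqref{e:cosh} gives
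\begin{equation}\label{e:denominator}
\ip{\pi_\theta(a_T)\phi_\theta}{\phi_\theta}\gg X^{-12\theta_0}=Z^{-1/20}.
\end{equation}
So in both cases $M$, $M'$ and $\Phi$ are $O(Z^{1/20})$ in this range of $T$. Let $w\ge0$ be supported in this range and equal to $1$ for $|T-2\log X|\le2$, with $\norm w_{C^1}\ll1$.

\emph{Correlations.} We first show that for distinct $p,q\in\calR$,
\begin{equation}\label{e:corr}
\sum_t\frac{w(T_t)}{t^2-4}\int_{\calP_t}D_p\Phi\,\overline{D_q\Phi}\,dm_t\ll Z^{-2/5}.
\end{equation}
Let $N=pq$ and $Y=Y_N$, so that $d_Y\ll Z^2$. Write $F_{(l)}(x)=F(x_l)$. By \eqref{e:DpDq} the left side of \eqref{e:corr} equals
\begin{multline*}
\calT_{\theta(\alpha_0-\alpha_1)}(F_{(0)}\bar F_{(1)},w)-\calT_{\theta\alpha_0}(F_{(0)},w\bar M)\\-\calT_{-\theta\alpha_1}(\bar F_{(1)},wM)+\calT_0(1,w|M|^2).
\end{multline*}
If $|\theta|>\theta_0$, only the first term is present. By Proposition \ref{p:gap} and Lemma \ref{l:closed}(2) it is $O(Z^2X^{-c/8})=O(Z^{-1})$.

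If $|\theta|\le\theta_0$, each term has $\beta=\theta'\alpha_0-\theta''\alpha_1$ and test function $F'(x_0)\overline{F''(x_1)}$, where each of the pairs $(\theta',F')$, $(\theta'',F'')$ is $(\theta,F)$ or $(0,1)$. Apply Lemma \ref{l:closed}(1) with $v=\phi_{\theta'}(x_0)\phi_{\theta''}(x_1)$. By \eqref{e:product} and \eqref{e:denominator} we may take $\varrho\gg Z^{-1/10}$, and the quotient in that lemma is
\[M_{\theta'}(T,F')\overline{M_{\theta''}(T,F'')}+O(Z^{-3/4+1/5}).\]
The four weights have $C^1$ norm $O(Z^{1/10})$, so the error in the lemma is $O(Z^{-4/5})$. Since $M_0(T,1)=1$, each of the four sums $\calT$ equals $\int w|M|^2dT+O(Z^{-2/5})$. The main terms cancel, which proves \eqref{e:corr}.

\emph{The diagonal.} The sum defining $D_p\Phi$ has at most two terms, unless $p^2\mid t^2-4$. That happens for $O(X/p^2)$ of the relevant $t$, and then there are at most $p+1$ terms. By \eqref{e:total}, the left side of \eqref{e:corr} with $q=p$ is $O(X^\varepsilon Z^{1/10})$. Hence the operator $D_\calR=|\calR|^{-1}\sum_{p\in\calR}D_p$ satisfies
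\begin{equation}\label{e:second}
\sum_{X\le t<2X}\int_{\calP_t}|D_\calR\Phi|^2dm_t\ll X^2Z^{-2/5}.
\end{equation}

\emph{Conclusion.} Put $\sigma(t)=|\calR|^{-1}\sum_{p\in\calR}(\frac{t^2-4}p)$. The sum of $(\frac{t^2-4}p)$ over a period is $-1$, and $Z^4\le X$. Expanding the square therefore gives $\sum_{X\le t<2X}\sigma(t)^2\ll X/|\calR|$. Call $t$ \emph{good} if $|\sigma(t)|\le\frac12$ and $p^2\nmid t^2-4$ for all $p\in\calR$. All but $O(X/|\calR|)$ of the $t\in[X,2X)$ are good. The others contribute $O(X^{2+\varepsilon}Z^{1/20-1})$ to the sum in the proposition.

For good $t$, Lemma \ref{l:Dp} gives $D_\calR\one_j=(1+\sigma(t))\one_j$. Since $D_\calR$ is symmetric,
\[\Big|\int_{\calP_t}\one_j\,\Phi\,dm_t\Big|\le2\int_{\calP_t}|D_\calR\Phi|\,dm_t.\]
By Cauchy--Schwarz, \eqref{e:total} and \eqref{e:second}, the sum of this over the good $t$ is $O(X^2Z^{-1/5})$. The proposition follows with $\delta_1=\min(\kappa/60,c/120)$.\qed

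\end{document}
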